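# Fluid interfaces are rough: an Aizenman–Higuchi theorem for the three-dimensional continuum Widom–Rowlinson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Three-dimensional lattice models at low temperature can have Gibbs states containing a rigid interface. Capillary-wave theory predicts that continuum fluids have no such states. We prove this for the continuum Widom–Rowlinson model at high activity, with any number $q$ of colours and with hard or soft repulsion. Every Gibbs measure on $\mathbb R^3$ is a mixture of $q$ translation-invariant phases. In a box of size $R$ with arbitrary boundary condition, the local distance from such a mixture is $O(1/\sqrt{\log R})$. The proof applies Richthammer's deformed translation, a tool for two-dimensional hard disks, to the interface alone.

## 1. Introduction

### 1.1 Results

Fix $d\in\{2,3\}$ and $q\ge2$. A configuration is a locally finite set of particles, each with a position in $\mathbb R^d$ and a colour in $\mathbb Z_q$. Particles of the same colour do not interact. *Unlike* particles interact through an even Borel potential $U:\mathbb R^d\to[0,\infty]$. Put $f=e^{-U}$. We assume:

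**(H)** $U$ vanishes outside a bounded set, $U$ is bounded below by a positive constant near $0$, and $f$ is continuous almost everywhere.

The Widom–Rowlinson model [WR] is the case $q=2$, $f(x)=\mathbf 1\{|x|_2>1\}$.

For a bounded Borel set $\Lambda$ and a configuration $\eta$, define $\mu_\Lambda^\eta$ as follows. Keep $\eta$ outside $\Lambda$. Inside $\Lambda$, take a Poisson process of intensity $z$ for each colour. Reweight by $\prod f(x-y)$, over unlike pairs with at least one particle in $\Lambda$, and normalize. A *Gibbs measure* is a probability measure satisfying $\mu=\int\mu_\Lambda^\eta\,\mu(d\eta)$ for all such $\Lambda$.

Write $\|\cdot\|_\Delta$ for total variation distance between the laws of the particles in $\Delta$, and set
$$T_R=\sqrt{\log R}\quad(d=3),\qquad T_R=\sqrt R\quad(d=2).$$

**Theorem 1.** Assume (H). There is $z_0=z_0(d,q,U)$ such that for each $z\ge z_0$ there are linearly independent, translation-invariant Gibbs measures $\mu^a$, $a\in\mathbb Z_q$, with the following properties.

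**(a)** The Gibbs measures are exactly the convex combinations of the $\mu^a$. All are translation invariant, and all are rotation invariant if $U$ is radial.

**(b)** For $R\ge2$, bounded $\Lambda\supset[-R,R]^d$ and any $\eta$, there is a probability vector $(\alpha_a)$ such that for every bounded $\Delta$,
$$\Big\|\mu_\Lambda^\eta-\sum_a\alpha_a\mu^a\Big\|_\Delta\le \frac{C_\Delta}{T_R}.$$
The constant $C_\Delta$ does not depend on $R$, $\Lambda$ or $\eta$.

**Corollary 2 (interface width).** Let $d=3$ and $z\ge z_0$. Let $F$ be a bounded local observable and $F_x$ its translate by $x$. For $R\ge4$, $\Lambda\supset[-R,R]^3$, any $\eta$ and $x,y\in[-R/2,R/2]^3$,
$$|\mu_\Lambda^\eta(F_x)-\mu_\Lambda^\eta(F_y)|\le C_F\,\frac{1+|x-y|}{\sqrt{\log R}}.$$

Thus the mean profile needs a distance of order at least $\sqrt{\log R}$ to pass from one phase to another.

*Proof.* For $|x-y|\le1$, apply (b) in a box centred at $x$ and use the invariance of the $\mu^a$. Then add up along the segment from $x$ to $y$. ∎

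The one-component Widom–Rowlinson fluid has formal weight $z^{\#X}\exp(-z'\,\mathrm{vol}\bigcup_{x\in X}B(x,1))$. For $z'=z$, forgetting one colour is an affine bijection from the two-colour Gibbs measures onto its Gibbs measures; see [DH, §2.5]. This gives:

**Corollary 3 (liquid and vapour).** For $z=z'$ large, the one-component fluid in $\mathbb R^3$ has exactly two extremal Gibbs measures. Both are invariant under translations and rotations.

### 1.2 Previous results

*Continuum phases.* Phase coexistence at high activity was proved by Ruelle [Ru], by Lebowitz and Lieb [LL] for soft repulsion, and by Georgii and Häggström [GH] for continuum Potts models. The homogeneous phases were studied by Pirogov–Sinai theory in [BKL]. Chayes, Chayes and Kotecký [CCK] proved that the surface tension exists. Dereudre and Houdebert [DH] identified the low-temperature coexistence line. None of these results excludes interface states in $\mathbb R^3$.

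*Lattice models.* The lattice analogue of Theorem 1 is false in three dimensions. Dobrushin [D] constructed rigid interfaces for the Ising model, and Bricmont, Lebowitz, Pfister and Olivieri [BLPO] did so for lattice Widom–Rowlinson models. In two dimensions, the Ising Gibbs measures were classified by Aizenman [A] and Higuchi [H]. Finite-volume versions for the Ising and Potts models, with error $R^{-1/2+\varepsilon}$, are in [CV, CDIV].

*Two-dimensional particle systems.* Richthammer proved translation invariance of the planar Widom–Rowlinson Gibbs measures at every activity [R1]. He proved displacement bounds for hard disks in [R2], extended to general interactions in [FR].

*Rough interfaces.* The width $\sqrt{\log R}$ of a fluid interface is predicted by capillary-wave theory [BLS, W]. Lower bounds of this order are known for effective height-function models [ISV, MP]. Laslier and Lubetzky [LaL] recently obtained a Gaussian free field limit for the low-temperature 3D Ising interface under tilted periodic boundary conditions.

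To my knowledge, it was open whether the continuum Widom–Rowlinson interface in $\mathbb R^3$ delocalizes, even for flat boundary conditions. Theorem 1 settles this at high activity for all boundary conditions, gives a lower bound of the predicted order on the width, and classifies all Gibbs measures. We do not treat intermediate activities or prove a matching upper bound on the width.

### 1.3 Method

Richthammer [R2] shifts particles according to a logarithmic profile, and slows the shift down so that particles near contact move together. Near-contacts are subcritical at any density if "near" is chosen small enough. The second-order cost of the shift is therefore comparable to the Dirichlet energy of the profile.

In $\mathbb R^3$ this energy diverges. We show that the bulk does not contribute to the cost if one observes only the interface. We record the interface relative to a grid of overlapping cells and deform the grid. The bulk cancels against the system with empty boundary condition (Lemmas 4 and 8). The slowed-down shift is then applied only to particles at the interface (Lemma 9). Since the interface has quadratic area growth (Lemma 6), the cost is that of a two-dimensional system.

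We implement the slow-down by splitting the interaction into a smooth part and rare bonds, as in [ISV, R1]. The use of quadratic growth with a logarithmic cutoff parallels the proof of De Giorgi's conjecture in $\mathbb R^3$ [AC].

**Conventions.** We write $|\cdot|$ for the maximum norm of a vector and the cardinality of a set. Let $V_r=\{i\in\mathbb Z^d:|i|\le r\}$, and let $N_r(S)$ be the $r$-neighbourhood of $S$ in $\mathbb Z^d$. After rescaling space,
$$f(x)\le\beta<1\quad(|x|\le4),\qquad f(x)=1\quad(|x|\ge r_0).$$
Put $K=\lceil 2r_0+4\rceil$ and $L=2K$. Constants $C,c>0$ may depend on $d,q,U,z$, and on nothing else unless indicated.

## 2. The interface

### 2.1 Overlapping cells

A *grid* is a family $y_i=i+\xi(i)$, $i\in\mathbb Z^d$, where $\xi:\mathbb R^d\to\mathbb R^d$ is $\frac14$-Lipschitz. The *standard grid* has $\xi=0$. Since $\mathrm{id}+\xi$ is onto, every point is within $5/8$ of some $y_i$.

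Fix a smooth $\varphi:\mathbb R^d\to[0,1]$, equal to $1$ on $\{|x|\le3/4\}$ and supported in $\{|x|\le1\}$. Set
$$\rho_i(x)=\frac{\varphi(x-y_i)^2}{\sum_j\varphi(x-y_j)^2},\qquad \lambda_i=z\int\rho_i,\qquad M_i=e^{\lambda_i}-1 .$$
The denominator lies in $[1,5^d]$. We have $\sum_i\rho_i=1$ and $5^{-d}z\le\lambda_i\le2^dz$.

*Cell* $i$ is the cube $y_i+[-1,1]^d$. Points in the same cell or in nearest-neighbour cells are within distance $4$. If cells $i$ and $j$ contain points within distance $r_0+1$, then $|i-j|\le K$.

Particles now also carry a *label* $i\in\mathbb Z^d$. The *content* $X_i$ of cell $i$ consists of the particles with label $i$. Its reference measure is the unnormalized Poisson measure
$$\Pi_i=\sum_{k\ge0}\frac1{k!}\big(z\rho_i(x)\,dx\otimes\text{counting measure on }\mathbb Z_q\big)^{\otimes k}.$$

Let $n>L+1$ be an integer. A *boundary condition for $V_n$* is a configuration $\eta$ contained in the union of the cells $j\notin V_n$. It can interact only with labels in $V_n\setminus V_{n-K}$. Define
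$$\mathbb P^\eta(dX)=\frac1{Z^\eta}B^\eta(X)\prod_{i\in V_n}\Pi_i(dX_i).$$
Here $B^\eta$ is the product of $f$ over unlike pairs within $X$ and between $X$ and $\eta$. Write $B=B^\emptyset$. We omit $\eta$ from $\mathbb P^\eta$ when it is fixed.

The following Markov property is immediate from the product form and the marking theorem for Poisson processes.

**(M)** Given the contents of the cells outside a sub-box, the remaining contents have a law of the same form. Likewise, suppose $\Lambda$ contains all cells of $V_n$, and label the particles of $\mu_\Lambda^\eta$ independently with probabilities $\rho_i(x)$. Given the particles with labels outside $V_n$, the others have law $\mathbb P^{\eta'}$ for a boundary condition $\eta'$.

### 2.2 Defects and polymers

A cell is *pure* if its content is nonempty and has a single colour, which we call $\theta_i$. Give each cell an independent uniform auxiliary colour, and let $\theta_i$ be that colour if the cell is impure. Let $J$ be the set of impure cells.

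The *defect set* $E$ of $(J,\theta)$ consists of $J$ and the endpoints of all nearest-neighbour edges $ij$ in $V_n$ with $\theta_i\ne\theta_j$.

Unless stated otherwise, paths and components in $\mathbb Z^d$ use steps of length at most $L$. A *polymer* is a finite nonempty connected set. Polymers are *compatible* if their distance exceeds $L$.

Put $V^\circ=V_{n-L-1}$. The **interface** $\Gamma$ is the union of the components of $E$ that are not contained in $V^\circ$. Set
$$\bar\Gamma=\Gamma\cup\{i:|i|\ge n\},\qquad S(\Gamma)=V_n\cap N_K(\bar\Gamma),\qquad D(\Gamma)=\mathbb Z^d\setminus N_L(\bar\Gamma).$$
The other components of $E$ are compatible polymers in $D(\Gamma)$. Note that $D(\emptyset)=V^\circ$.

A *pattern on $\Gamma$* is a pair $(J,\theta)$ on $V_n$ with defect set $\Gamma$. A *pattern on a polymer $\gamma$* is a pair $(J,\theta)$ on $\mathbb Z^d$ with $\theta$ finitely supported and defect set $\gamma$. Given $(J,\theta)$, put
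$$\pi_i=\begin{cases}M_i^{-1}\,\Pi_i|_{\text{pure of colour }\theta_i},& i\notin J,\\ (qM_i)^{-1}\,\Pi_i|_{\text{impure}},& i\in J.\end{cases}$$
For $i\notin J$ this is a probability measure. Define
$$w(\gamma)=\sum_{\text{patterns on }\gamma}\int B\prod_{i\in N_K(\gamma)}d\pi_i,\qquad 
A(\Gamma)=\sum_{\text{patterns on }\Gamma}\int B^\eta\prod_{i\in S(\Gamma)}d\pi_i. \tag{1}$$
Let $\Xi(D)$ be the sum of $\prod w(\gamma)$ over compatible families of polymers in $D$. The corresponding probability measure on families is the *polymer gas* in $D$. Any given polymers all occur in the gas with probability at most the product of their weights.

**Lemma 4.** The probability $p(\Gamma)$ that the interface equals $\Gamma$ is
$$p(\Gamma)=\frac{Z^\emptyset\,\mathbb P^\emptyset(\Gamma=\emptyset)}{q\,Z^\eta}\;A(\Gamma)\;\frac{\Xi(D(\Gamma))}{\Xi(V^\circ)}. \tag{2}$$
Given $\Gamma$ and its pattern, the other components of $E$ form the polymer gas in $D(\Gamma)$.

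*Proof.* Let $\gamma\subset V^\circ$ be a component of $E$. Restrict the $\mathbb Z_q$-valued gradient of $\theta$ to the edges with both ends in $\gamma$, and extend it by zero to $\mathbb Z^d$. A unit square containing such an edge lies in $V_n$ and meets no other component. So the restriction has zero circulation around every unit square, and is the gradient of a function $\theta^\gamma$. Since $d\ge2$, we can take $\theta^\gamma=0$ outside the bounding box of $\gamma$.

Put $\theta^\Gamma=\theta-\sum_\gamma\theta^\gamma$. Then $(J\cap\gamma,\theta^\gamma)$ and $(J\cap\Gamma,\theta^\Gamma)$ are patterns. Conversely, patterns on $\Gamma$ and on compatible polymers in $D(\Gamma)$ add up to a pair $(J,\theta)$ with exactly these defects. So the decomposition is a bijection.

The probability of $(J,\theta)$ is
$$\frac{\prod_{i\in V_n}M_i}{Z^\eta}\int B^\eta\prod_{i\in V_n}d\pi_i .$$
If unlike particles have labels $i,j$ with $|i-j|\le K$, then the lattice box spanned by $i$ and $j$ contains a defect. Both labels therefore lie in the same one of the disjoint sets $S(\Gamma)$, $N_K(\gamma)$. The integral factorizes over these sets, and each remaining cell contributes $1$.

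The sets $N_K(\gamma)$ and $N_K(\bar\Gamma)$ are connected by nearest-neighbour steps, and the latter is unbounded. Hence $\theta-\theta^\gamma$ is constant on $N_K(\gamma)$, and $\theta=\theta^\Gamma$ on $S(\Gamma)$. By colour symmetry, the factors are the integrals in (1). This proves the second assertion and gives
$$p(\Gamma)=(Z^\eta)^{-1}A(\Gamma)\,\Xi(D(\Gamma))\prod_iM_i.$$
For $\eta=\emptyset$ we have $A(\emptyset)=q$. Using this case to eliminate $\prod_iM_i$ gives (2). ∎

**Lemma 5.** There is $\delta=\delta(z)>0$, tending to $0$ as $z\to\infty$, such that for every grid
$$w(\gamma)\le\delta^{|\gamma|},\qquad A(\Gamma)\le q\,\delta^{|\Gamma|}.$$
Suppose that in each integral defining $w(\gamma)$, one or two of the $\pi_i$ are replaced by signed measures whose total variation norms have product at most $\sigma$. Then the result has absolute value at most $C\sigma\delta^{|\gamma|}$.

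*Proof.* Fix a pattern. Choose a maximal family of disjoint nearest-neighbour pairs of pure cells with different colours. Call these pairs, and the individual impure cells, *blocks*. Each defect lies in or next to a block, so there are at least $|\gamma|/(4d+2)$ blocks. Bound by $1$ every factor $f$ that is not internal to a block.

A pair containing cell $i$ contributes at most $(e^{\beta\lambda_i}-1)/M_i$.

Consider an impure cell with $k\ge1$ particles. If $m\ge1$ of them differ from a most frequent colour, there are at least $mk/q$ unlike pairs. So the cell contributes at most
$$\frac1{M_i}\Big(1+\sum_{k\ge1}\frac{\lambda_i^k}{k!}c_k\Big),\qquad c_k=q\big[(1+q\beta^{k/q})^k-1\big].$$
Since $c_k\to0$, each block contributes at most some $\varepsilon=\varepsilon(z)>0$ with $\varepsilon(z)\to0$. We take $z$ large enough that $\varepsilon<1$.

A pattern on $\gamma$ is determined by $J\subset\gamma$ and the gradient on the edges within $\gamma$. So there are at most $(2q^d)^{|\gamma|}$ patterns. For $\Gamma$ there is one further factor $q$. Take $\delta=2q^d\varepsilon^{1/(4d+2)}$. For the last assertion, discard the at most two blocks containing the modified cells. ∎

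The number of polymers of size $s$ containing $0$ is at most exponential in $s$, with a rate independent of $z$. From now on $z$ is so large that
$$\sum_{\gamma\ni0}(9\delta)^{|\gamma|}\le(2L+1)^{-d}. \tag{3}$$

**Lemma 6 (area growth).** For every grid, boundary condition and integer $1\le r\le n$,
$$\mathbb E\exp|\bar\Gamma\cap V_r|\le\exp(Cr^{d-1}).$$

*Proof.* Let $Z'$ be the partition function in $V_{n-K}$ with empty boundary condition. Leaving the other cells empty gives $Z^\eta\ge Z'$. Dropping their interactions gives $Z^\emptyset\le e^{Cn^{d-1}}Z'$. Every component of $\Gamma$ meets $V_n\setminus V^\circ$. So (2), (3) and Lemma 5 give
$$\mathbb E e^{|\Gamma|}\le e^{Cn^{d-1}}\prod_{i\in V_n\setminus V^\circ}\Big(1+\sum_{\gamma\ni i}(e\delta)^{|\gamma|}\Big)\le e^{C'n^{d-1}}.$$
Adding the sites with $|i|=n$ proves the case $r=n$.

If $\Gamma'$ is the interface of the configuration restricted to a sub-box, then
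$$\bar\Gamma\subset\bar\Gamma'. \tag{4}$$
To see this, follow a path of defects until it first reaches the boundary or exterior of the sub-box. Now apply (M) in $V_r$. The cases $r\le L+1$ are trivial. ∎

## 3. Deforming the grid

Let $n$ be large, and put $T=T_n$ and $\ell=n^{2/3}$. Let $u:\mathbb R^d\to[0,1]$ be continuous, equal to $1$ for $|x|\le\ell$ and to $0$ for $|x|\ge n/2$. In between, let it be affine in $\log|x|$ if $d=3$, and affine in $|x|$ if $d=2$. Write $u_i=u(i)$ and
$$g_i=\frac1{(\ell+|i|)\log n}\quad(d=3),\qquad g_i=\frac1n\quad(d=2).$$
Then
$$g_j\le(1+|i-j|)\,g_i,\qquad |u_i-u_j|\le Cg_i(1+|i-j|)^2. \tag{5}$$

Fix $v\in\mathbb Z^d$ with $|v|\le T$. For $n$ large and $t\in(-1,2)$, the points
$$y_i(t)=i+tu_iv$$
form a grid. The cells outside $V_n$ do not move, so we can fix one boundary condition $\eta$ for all $t$. An index $t$ refers to this grid.

By Lemma 6 and Jensen's inequality, $\mathbb E_t|\bar\Gamma\cap V_r|\le Cr^{d-1}$. Therefore
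$$\sum_{i\in V_n}g_i^2\,\mathbb P_t(i\in\bar\Gamma)\le CT^{-2}.$$
For $d=2$ this is immediate. For $d=3$, the set $V_\ell$ and each of the $O(\log n)$ dyadic shells around it contribute $O(\log^{-2}n)$.

For $i\in V_n$, a nearest point of $\bar\Gamma$ can be chosen in $V_n$. So by (5), for all $r\ge1$,
$$\sum_{i\in V_n}g_i^2\,\mathbb P_t\big(\operatorname{dist}(i,\bar\Gamma)\le r\big)\le Cr^{d+2}\,T^{-2}. \tag{6}$$

Our main estimate bounds the Fisher information of the interface.

**Proposition 7.** For $t\in[0,1]$,
$$I(t):=\sum_{\Gamma:\,p_t(\Gamma)>0}\frac{(\partial_tp_t(\Gamma))^2}{p_t(\Gamma)}\le C\,\frac{|v|^2}{T^2}.$$

We treat the three factors of (2) in turn.

### 3.1 The first factor is constant

For $i\notin V_{n-L-2}$, the function $\rho_i^t$ does not depend on $t$. Since $\sum_i\rho_i^t=1$, neither does $\sum_{i\in V_{n-L-2}}\rho_i^t$. Thus, after the labels in $V_{n-L-2}$ are merged into a single label, the reference Poisson measure does not depend on $t$.

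The functions $B^\eta$ and $B$ ignore labels. The event $\{\Gamma=\emptyset\}$ depends only on the contents and auxiliary colours of cells outside $V_{n-L-2}$. Hence $Z^\eta$, $Z^\emptyset$ and $\mathbb P^\emptyset(\Gamma=\emptyset)$ do not depend on $t$.

### 3.2 The bulk factor

For $\tau\in\mathbb R$, view cell $i$ in a frame moving with velocity $\tau v$:
$$\rho_i^{t+s}(x+s\tau v)=\frac{\varphi\big(x-y_i(t)+s(\tau-u_i)v\big)^2}{\sum_j\varphi\big(x-y_j(t)+s(\tau-u_j)v\big)^2}. \tag{7}$$
Where the numerator is nonzero, only indices with $|j-i|\le K$ contribute. Put
$$\vartheta=|v|\max_{|j-i|\le K}|\tau-u_j|.$$
The $k$-th $s$-derivative of (7) is bounded by $C\vartheta^k$ for $k=1,2$. Using $-(\log\phi^2)''=2(\phi'^2-\phi\phi'')/\phi^2$ for the numerator, we also get
$$-\partial_s^2\log\rho_i^{t+s}(x+s\tau v)\big|_{s=0}\le \frac{C\vartheta^2}{\rho_i^t(x)}\qquad\text{when }\rho_i^t(x)>0. \tag{8}$$

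Differentiating the series for $\Pi_i$ term by term shows that, in the moving frame, $\pi_i$ is twice continuously differentiable in total variation. The $k$-th derivatives of $\pi_i$ and $M_i$ are bounded by $C\vartheta^k$. Taking $\tau=u_i$ gives
$$|\partial_t^2\log M_i|\le C|v|^2g_i^2. \tag{9}$$

**Lemma 8.** For every interface $\Gamma$,
$$\Big|\partial_t^2\log\frac{\Xi_t(D(\Gamma))}{\Xi_t(V^\circ)}\Big|\le C|v|^2\sum_{i\in\Gamma}g_i^2 .$$

*Proof.* Fix a polymer $\gamma$ and $j\in\gamma$. Since $B$ is translation invariant, we may compute $w_t(\gamma)$ in the frame with $\tau=u_j$. By (5), each cell of $N_K(\gamma)$ then has $\vartheta\le C|v|g_j|\gamma|^2$. The Leibniz rule and the last part of Lemma 5 give
$$|\partial_t^kw_t(\gamma)|\le C\big(|v|g_j|\gamma|^3\big)^k\delta^{|\gamma|},\qquad k=1,2. \tag{10}$$

We use the cluster expansion [KP], in the form of [FV, Theorem 5.4]. The weights $\hat w(\gamma)=(e\delta)^{|\gamma|}$ satisfy its hypothesis
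$$\sum_{\gamma\text{ incompatible with }\gamma'}\hat w(\gamma)e^{|\gamma|}\le|\gamma'|,$$
by (3). The expansion then gives
$$\log\Xi_t(D)=\sum_{\mathcal C\text{ in }D}\omega(\mathcal C)\prod_{\gamma\in\mathcal C}w_t(\gamma),\qquad \sum_{\mathcal C\text{ covering }i}|\omega(\mathcal C)|(e\delta)^{\|\mathcal C\|}\le1. \tag{11}$$
Here $\mathcal C$ runs over finite sequences of polymers with connected union, and $\|\mathcal C\|$ is the sum of their sizes. The coefficients $\omega(\mathcal C)$ are combinatorial and independent of $t$.

In the logarithm of the ratio, only clusters meeting $N_L(i)$ for some $i\in\Gamma$ remain. If such a cluster has $\|\mathcal C\|=s$, then $g_j\le Csg_i$ at all its sites. By (10),
$$\Big|\partial_t^2\prod_{\gamma\in\mathcal C}w_t(\gamma)\Big|\le C|v|^2g_i^2s^8\delta^s\le C'|v|^2g_i^2(e\delta)^s .$$
The first derivative obeys an analogous bound, so termwise differentiation is justified. Summing with (11) proves the lemma. ∎

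### 3.3 The interface factor

The interface is attached to the boundary and cannot be translated rigidly. Here we use the slowed-down shift.

**Lemma 9.**
$$-\sum_{\Gamma:\,p_t(\Gamma)>0}p_t(\Gamma)\,\partial_t^2\log A_t(\Gamma)\le C|v|^2T^{-2}.$$

*Proof.* **Step 1: subcritical bonds.** Let $f_\epsilon(x)=\inf_{|y-x|<\epsilon}f(y)$. Convolve $\sqrt{f_\epsilon}$ with a smooth even probability density supported in $\{|x|<\epsilon\}$, and let $h$ be the square of the result. Then $0\le h\le f$, and $h\to f$ at continuity points of $f$ as $\epsilon\to0$. By (H), we can fix $\epsilon<1/2$ so that
$$f=h+b,\qquad b\ge0,\qquad qz\int b\le\tfrac12. \tag{12}$$
The function $\sqrt h$ is smooth. For $|x|\ge r_0+1$ we have $h=1$ and $b=0$.

Index the particles by $k$, with positions $x_k$ and labels $i_k$. Expand
$$B(X)=\sum_G\ \prod_{kl\in G}b(x_k-x_l)\prod_{kl\notin G}h(x_k-x_l),$$
where $G$ runs over sets of unlike pairs and both products are over unlike pairs. This extends $\mathbb P_t$ to a joint law of the configuration and a graph $G$ of *bonds*.

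Only graphs whose bonds join labels within distance $K$ contribute, and we keep only those. The factorization of Lemma 4 holds for the extended law. In particular, no bond joins $S(\Gamma)$ to its complement.

Let $\kappa_k$ be the maximal length of a self-avoiding $G$-path starting at $k$. Define
$$Y_k=\frac1{\rho^t_{i_k}(x_k)}+\sum_{\substack{l\text{ unlike }k,\ kl\notin G\\ |x_k-x_l|\le r_0+1}}\frac1{h(x_k-x_l)},\qquad 
H=\sum_{k:\,i_k\in S(\Gamma)}g_{i_k}^2(1+\kappa_k)^4\,Y_k .$$

**Step 2: the shift.** Fix $t$ and $\Gamma$ with $p_t(\Gamma)>0$. Put $\hat A_t=A_t(\Gamma)\prod_{i\in S(\Gamma)}M_i$. We claim that
$$-\partial_t^2\log\hat A_t\le C|v|^2\,\mathbb E_t[H\mid\Gamma]. \tag{13}$$

The quantity $\hat A_{t+s}$ is a sum of integrals over particle positions, with positive coefficients independent of $s$. The sum runs over patterns, over the numbers and colours of particles in the cells of $S(\Gamma)$, and over $G$. In each term, set
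$$\tau_k=\min\{u_{i_l}: l\text{ is in the }G\text{-component of }k\},$$
and substitute $x_k\mapsto x_k+s\tau_kv$. The numbers $\tau_k$ depend only on $G$ and the labels, so the Jacobian is $1$.

The factors $b$ do not change. The factors involving $\eta$ occur only for labels outside $V_{n-K}$. Such particles have $\tau_k=0$, so these factors do not change either. The integrand becomes
$$F_s=F_*\prod_k\rho_{i_k}^{t+s}(x_k+s\tau_kv)\prod_{kl\notin G}h\big(x_k-x_l+s(\tau_k-\tau_l)v\big),$$
where $0\le F_*\le1$ does not depend on $s$. It is nonnegative and smooth in $s$, with bounded derivatives and bounded support in the positions.

Labels in the $G$-component of $k$ are within $K\kappa_k$ of $i_k$. By (5),
$$|\tau_k-u_j|\le Cg_{i_k}(1+\kappa_k)^2\qquad\text{for }|j-i_k|\le K. \tag{14}$$

Consider a point with $F_0>0$, and compute $-\partial_s^2\log F_s$ at $s=0$. The factors $\rho$ are controlled by (8) and (14). A factor $h$ contributes only if $|x_k-x_l|\le r_0+1$, in which case $|i_k-i_l|\le K$. Since $\sqrt h$ is smooth, its contribution is at most
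$$\frac{C|v|^2(\tau_k-\tau_l)^2}{h(x_k-x_l)}\le C'|v|^2\,\frac{g_{i_k}^2(1+\kappa_k)^4+g_{i_l}^2(1+\kappa_l)^4}{h(x_k-x_l)} .$$
Thus $-(\log F)''\le C|v|^2H$ at $s=0$. It follows that for every $\zeta\in\mathbb R$,
$$F''-2\zeta F'+\zeta^2F=F\big[(\log F)''+((\log F)'-\zeta)^2\big]\ge-C|v|^2HF .$$
Where $F_0=0$, we have $F'=0$ and $F''\ge0$, so the left side is nonnegative.

Integrate and sum. Termwise differentiation is valid because the sum over $G$ is finite for given particle numbers, and the Poisson series converges with two derivatives. We obtain
$$\hat A''-2\zeta\hat A'+\zeta^2\hat A\ge-C|v|^2\,\hat A\;\mathbb E_t[H\mid\Gamma].$$
The choice $\zeta=\hat A'/\hat A$ gives (13).

**Step 3: the expected cost.** Let $W_m(k)$ be the number of self-avoiding $G$-paths of length $m$ starting at $k$. Then $(1+\kappa_k)^4\le\sum_{m\ge0}(1+m)^4W_m(k)$. We claim that for $i\in V_n$,
$$\mathbb E_t\Big[\mathbf 1\{i\in S(\Gamma)\}\sum_{k:\,i_k=i}Y_kW_m(k)\Big]\le C(1+m)2^{-m}\,\mathbb P_t\big(\operatorname{dist}(i,\bar\Gamma)\le C(m+1)\big). \tag{15}$$

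Each term on the left singles out the $m+1$ particles of a path, and possibly one more particle $l$ from the sum in $Y_k$. Delete these particles and keep the auxiliary colours.

The defect set changes only within distance $K(m+1)+1$ of $i$. Before the deletion, $\bar\Gamma$ contained a path from $N_K(i)$ to infinity. The part of this path after its last visit to the modified region survives. So after the deletion,
$$\operatorname{dist}(i,\bar\Gamma)\le K(m+1)+1+L. \tag{16}$$

Apply the multivariate Mecke identity for $\prod_j\Pi_j$. It replaces the sum over the distinguished particles by integrals against $z\rho^t_j(x)\,dx$, summed over labels and colours. Sum over the bond status of every unspecified pair involving a distinguished particle. This produces factors $f\le1$, which we drop. We also drop the interactions of the distinguished particles with $\eta$.

The remaining configuration has exactly the weight defining $\mathbb P_t$, and it satisfies (16). The integrals over the distinguished particles are bounded as follows.

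- Each of the $m$ steps of the path contributes at most $qz\int b\le1/2$, because $\sum_j\rho^t_j=1$.
- The first particle contributes at most $qz2^d$, with or without the factor $1/\rho_i^t$.
- In a term involving $l$, the weight $h$ of the pair $kl\notin G$ cancels the factor $1/h$. If $l$ is on the path, there are at most $m$ choices for it. Otherwise it contributes at most $qz(2r_0+2)^d$.

This proves (15). By (6),
$$\mathbb E_tH\le CT^{-2}\sum_{m\ge0}(1+m)^{d+7}2^{-m}\le C'T^{-2}.$$
By (9) and (6), the factors $M_i$ contribute at most $C|v|^2T^{-2}$ on average. Together with (13), this proves the lemma. ∎

*Proof of Proposition 7.* There are finitely many interfaces, and each $p_t(\Gamma)$ is nonnegative and $C^2$. Where $p=0$, we have $p'=0$ and $p''\ge0$. Since $\sum_\Gamma p''=0$,
$$I(t)=\sum_{p>0}\big(p''-p\,(\log p)''\big)\le-\sum_{p>0}p\,(\log p)''.$$
Insert (2). Apply §3.1 to the first factor, Lemma 9 to the second, and Lemma 8 with (6) to the third. ∎

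## 4. Delocalization

**Theorem 10.** For the standard grid, every boundary condition and every $|i|\le n/2$,
$$\mathbb P(i\in\bar\Gamma)\le C/T_n .$$

*Proof.* We may assume that $n$ is large. By (M) and (4), applied in the box $i+V_{\lfloor n/2\rfloor}$, it suffices to treat $i=0$.

**Step 1: comparison with a translate.** Let $\Phi$ be a function of $\Gamma\cap V_T$ with $0\le\Phi\le M$. We claim that for $v\in V_T$,
$$\sqrt{\mathbb E\,\Phi(\Gamma)}\le\sqrt{\mathbb E\,\Phi(\Gamma-v)}+C|v|\sqrt M/T. \tag{17}$$
Assume $v\ne0$. By Cauchy–Schwarz, $|\partial_t\mathbb E_t\Phi|\le\sqrt{I(t)\,M\,\mathbb E_t\Phi}$. Proposition 7 therefore gives
$$\big|\sqrt{\mathbb E_0\Phi}-\sqrt{\mathbb E_1\Phi}\big|\le C|v|\sqrt M/T .$$

For $|i|\le\ell-K$ we have $\rho_i^1=\rho^0_{i+v}$. Merge all other labels, as in §3.1. This shows that $(X_i)_{|i|\le\ell-K}$ under $\mathbb P_1$ has the same law as $(X_{i+v})_{|i|\le\ell-K}$ under $\mathbb P_0$.

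Call a defect *long* if a path of defects joins it to a site at distance at least $\ell/2$. This depends only on cells within distance $\ell/2+L+1$. Since $T=o(\ell)$, the long defects in $V_T$ under $\mathbb P_1$ have the law of the long defects in $v+V_T$ under $\mathbb P_0$, translated by $-v$.

In $V_{2T}$, the set of long defects agrees with $\Gamma$ unless a polymer of size at least $\ell/(2L)$ meets $V_{2T}$. By Lemmas 4 and 5 and (3), this has probability at most $CT^de^{-\ell/(2L)}\le T^{-2}$, for either grid. Hence
$$|\mathbb E_1\Phi(\Gamma)-\mathbb E_0\Phi(\Gamma-v)|\le2MT^{-2},$$
and (17) follows.

**Step 2: iteration over scales.** For $r$ a power of two, put
$$Q_r=\{0,\dots,r-1\}^d,\qquad m(r)=r^{-d}\,\mathbb E|\Gamma\cap Q_r|.$$
Let $r_1$ and $r_2$ be the largest powers of two not exceeding $\sqrt T$ and $T$, respectively.

Choose $v\in Q_{r_1}$ with $\mathbb P(v\in\Gamma)\le m(r_1)$. Applying (17) to $\Phi=\mathbf 1\{0\in\Gamma\}$ gives
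$$\sqrt{\mathbb P(0\in\Gamma)}\le\sqrt{m(r_1)}+CT^{-1/2}.$$

For $r_1\le r<r_2$, take $\Phi=\min(|\Gamma\cap Q_r|,C_1r^{d-1})$. By Lemma 6 and the inequality $x_+\le e^x$, a large constant $C_1$ ensures that $r^dm(r)\le\mathbb E\Phi+e^{-r}$.

The translates $Q_r+v$, $v\in\{0,r\}^d$, partition $Q_{2r}$. So one of these $v$ satisfies $\mathbb E\Phi(\Gamma-v)\le r^dm(2r)$. Now (17) gives
$$\sqrt{m(r)}\le\sqrt{m(2r)}+C\sqrt r/T+e^{-r/2}.$$
Over dyadic $r\in[r_1,r_2)$, the error terms sum to $O(T^{-1/2})$. Finally, $m(r_2)\le C/T$ by Lemma 6. Thus $\sqrt{\mathbb P(0\in\Gamma)}\le CT^{-1/2}$. ∎

## 5. Proof of Theorem 1

We use the standard grid throughout this section.

### 5.1 The pure phases

For finite $D\subset\mathbb Z^d$ and $a\in\mathbb Z_q$, define a law $\nu_D^a$ on the contents of all cells as follows.

1. Sample the polymer gas in $D$.
2. Independently for each polymer $\gamma$, sample a pattern $(J^\gamma,\theta^\gamma)$ and the contents of $N_K(\gamma)$ from the normalized integrand of $w(\gamma)$.
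3. Set $\theta=a+\sum_\gamma\theta^\gamma$. Add the constant $\theta-\theta^\gamma$ to all colours in $N_K(\gamma)$.
4. Fill each remaining cell independently with pure content of colour $\theta_i$, according to $\pi_i$.

Fix a window $V_k$. Call a finite set *visible* if its bounding box meets $V_{k+K}$. Given the polymers, the law of the contents of $V_k$ depends only on $a$ and the visible polymers.

**Lemma 11.** If $D,D'\supset V_r$, the laws of the contents of $V_k$ under $\nu_D^a$ and $\nu_{D'}^a$ are within total variation distance $C_ke^{-cr}$.

*Proof.* We use the standard disagreement-percolation swap. Sample the two gases independently and take the union of all their polymers.

If $S$ is a component of this union, then $S=S_1\cup S_2$, where the components of $S_j$ are polymers of the $j$-th gas. So a given $S$ is a component with probability at most $(3\delta)^{|S|}$. A visible component of size $s$ lies in $V_{k+K+Ls}$. By (3), some visible component leaves $V_r$ with probability at most
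$$\sum_{s\ge\max(1,(r-k-K)/L)}|V_{k+K+Ls}|\,3^{-s}\le C_ke^{-cr}.$$

On the complementary event, exchange the two gases inside all visible components. This is a measure-preserving involution of that event. It exchanges the visible polymers, because each lies in a visible component. ∎

Hence $\nu^a_{V_r}$ converges locally in total variation as $r\to\infty$. Let $\mu^a$ be the limit, with labels forgotten.

To see that $\mu^a$ is Gibbs, condition $\mathbb P^\emptyset$ on $\{\Gamma=\emptyset,\ \theta^\Gamma\equiv a\}$. By the factorization in Lemma 4, the result is $\nu^a_{V^\circ}$ restricted to the cells of $V_n$. The conditioning involves only cells outside $V_{n-L-2}$. By (M), the Gibbs equation therefore holds in any fixed bounded region once $n$ is large. It passes to the limit because the interaction has finite range.

Let $\mathcal B_a$ be the event that $[-1,1]^d$ contains at least one particle and that all particles there have colour $a$. These events are disjoint. Under $\nu^a_D$, the event $\mathcal B_a$ occurs whenever no polymer is visible from $V_2$. The probability of a visible polymer tends to $0$ with $\delta$, uniformly in $D$. Increasing $z_0$, we obtain
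$$\mu^a(\mathcal B_a)\ge\tfrac34,\qquad\sum_{a'\ne a}\mu^a(\mathcal B_{a'})\le\tfrac14. \tag{18}$$
The matrix $(\mu^a(\mathcal B_{a'}))$ is strictly diagonally dominant, so the $\mu^a$ are linearly independent.

### 5.2 Part (b)

We may assume that $R$ is large. Take $n=\lfloor R\rfloor-1$. By (M), it suffices to prove the bound for $\mathbb P^\eta$, uniformly in $\eta$, and then average. Set
$$\alpha_a=\mathbb P^\eta(\theta^\Gamma_0=a).$$
Choose $k$ so that all cells meeting $\Delta$ belong to $V_k$. Enlarging $C_\Delta$, we may assume $k\le n$.

Condition on $\Gamma$ and its pattern. Put $a=\theta_0^\Gamma$ and $r=\operatorname{dist}(0,\bar\Gamma)-L-1$. If $r\ge k$, then $V_r\subset D(\Gamma)$ and $\theta^\Gamma\equiv a$ on $V_r$. By the factorization in Lemma 4, the contents of $V_k$ then have the same law as under $\nu^a_{D(\Gamma)}$.

By Lemma 11, the conditional law in $\Delta$ is within $C_\Delta e^{-c\operatorname{dist}(0,\bar\Gamma)}$ of $\mu^a$. For $r<k$ this bound is trivial after enlarging $C_\Delta$. Averaging and using Theorem 10,
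$$\Big\|\mathbb P^\eta-\sum_a\alpha_a\mu^a\Big\|_\Delta\le C_\Delta\Big(\sum_{|i|\le n/2}e^{-c|i|}\,\mathbb P^\eta(i\in\bar\Gamma)+e^{-cn/2}\Big)\le\frac{C'_\Delta}{T_R}.$$

### 5.3 Part (a) and invariance

Let $\mu$ be a Gibbs measure. Average (b) over $\eta\sim\mu$, with $\Lambda=[-R,R]^d$. Let $R\to\infty$ along a subsequence on which the averaged probability vectors converge. This gives $\mu=\sum_a\alpha_a\mu^a$. Conversely, every such mixture is Gibbs. So the Gibbs measures form a simplex whose extreme points are exactly the $\mu^a$.

Each translation permutes these extreme points. By the Gibbs and Mecke equations and $f\le1$, a Gibbs measure has particle intensity at most $qz$. Hence the probability of $\mathcal B_a$ under the translate of $\mu^a$ by $x$ is continuous in $x$. It takes finitely many values, so it is constant. By (18), every translate of $\mu^a$ equals $\mu^a$.

If $U$ is radial, the same argument applies to the connected group $SO(d)$. ∎
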